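# Hidden dualities are generic in 1D quasiperiodic chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gonçalves, Amorim, Castro and Ribeiro conjectured that, at a generic extended-to-localized transition in one dimension, the Fermi surfaces of commensurate approximants take the self-dual Aubry-André form. We prove this for nearest-neighbor chains with an analytic quasiperiodic potential. Take any one-parameter family of such chains and add an arbitrarily small random analytic potential. With probability one, *every* critical point of the coupling-energy plane then has acceleration one, which makes the higher harmonics of the Fermi surface exponentially small. The result holds at each frequency in an explicit class of full measure that includes the golden mean. The proof treats the approximants as an integrable system and bounds the area of the set of parameters where several harmonics compete.

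## I. Introduction

Quasiperiodic chains can have localization transitions already in one dimension. In the Aubry-André model, a duality between real and momentum space fixes the transition [1]. Other potentials usually produce mobility edges, and explicit dualities are known only in special cases, such as Ref. [2].

Ref. [3] proposed that dualities are nevertheless the rule. It studied commensurate approximants (CA) as functions of a phase shift $\varphi$ and a boundary twist $\kappa$. In the models examined, the generalized Fermi surface (FS) near the transition retained only the fundamental harmonics and was self-dual under $\varphi\leftrightarrow\kappa$. The disappearance of the higher harmonics became the central conjecture of a later renormalization-group theory [4]. The support for it was numerical, together with exactly solvable examples.

Avila's global theory [5] attaches to each critical point an integer $k\geq1$, the acceleration. As we show below, it identifies the highest marginal harmonic of the FS. The conjecture therefore requires $k=1$. Avila proved that critical points lie on countably many hypersurfaces, and that a typical *single* chain has none. A family that passes from extended to localized states cannot avoid them, and his theorem does not say which $k$ it meets.

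Acceleration one is not generic everywhere. The density of operators of this "Type I" was conjectured in Ref. [6]. However, Refs. [7,8] showed that in the localized phase higher accelerations occupy sets of energies of positive measure, and do so on open sets of potentials [7].

In this paper we prove that the transition behaves differently: a generic family meets no critical point with $k\geq2$. To our knowledge this was not known for any irrational frequency.

Sec. II states the results and Sec. III sets up the tools. Sec. IV derives the FS at acceleration one. Sec. V proves the area estimate, and Sec. VI deduces genericity from it. Two lemmas are proved in the appendices.

## II. Main Results

*Model.*— We consider

$$H=\sum_n\big(c^\dagger_{n+1}c_n+\text{h.c.}\big)+\sum_n\mathcal V(x+n\tau)\,c_n^\dagger c_n .\tag{1}$$

The potential belongs to the Banach space $\mathfrak B$ of real 1-periodic functions that are holomorphic for $|\mathrm{Im}\,x|<\ell$ and continuous up to the boundary. We fix $\tau\in(0,1)$ with

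$$\mathrm{dist}(n\tau,\mathbb Z)\geq\gamma\,n^{-s}\quad(n\geq1),\qquad\text{for some }\gamma>0,\ 1\le s<2.\tag{2}$$

Almost every $\tau$, and every algebraic irrational, satisfies (2).

Put $f=E-\mathcal V$. The transfer matrix is

$$S_f(x)=\begin{pmatrix}f(x)&-1\\1&0\end{pmatrix}.$$

Let $L(f;y)$ be the Lyapunov exponent of $S_f(x+iy)$, and write $L(f)=L(f;0)$. The acceleration is $k=\frac1{2\pi}\partial_yL(f;0^+)$.

Following Refs. [5,9], an energy in the spectrum is

- *extended* (subcritical) if $L(f)=0$ and $k=0$;
- *localized* (supercritical) if $L(f)>0$;
- *critical* if $L(f)=0$ and $k\geq1$.

The first two regimes are open within the spectrum, so every point of a mobility edge is critical.

*Generic transitions.*— Choose any $\epsilon_m>0$ with $\sum_m\epsilon_me^{2\pi m\ell}<\infty$, and let

$$w(x)=\sum_{m\geq1}\epsilon_m\,(a_m\cos2\pi mx+b_m\sin2\pi mx),$$

where the $a_m,b_m$ are independent and uniform on $[-1,1]$.

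**Theorem 1.** *Let $t\mapsto\mathcal V_t\in\mathfrak B$ be any $C^1$ family on an interval. With probability one, every critical point $(t,E)$ of the family $\mathcal V_t+w$ has acceleration one. On a compact interval, the families with this property are open and dense in the $C^1$ topology.*

*Fermi surfaces.*— For a CA with frequency $p/Q$ in lowest terms, let $M(x)$ be the transfer matrix of one unit cell. Its trace depends on $x$ only through $\varphi=2\pi Qx$. The FS is the curve $\mathrm{tr}\,M=2\cos\kappa$.

**Theorem 2.** *Let $f_0$ be critical with acceleration one. On a neighborhood of $f_0$ there is an analytic function $\Lambda(f)$ such that an energy in the spectrum is extended, critical or localized according as $\Lambda<0$, $\Lambda=0$ or $\Lambda>0$. For $p/Q$ close to $\tau$, the FS is*

$$2\cos\kappa=c_0+2V_Q\cos(\varphi-\varphi_0)+O\big(V_Qe^{-cQ}\big),\tag{3}$$

*with $c>0$. Moreover $Q^{-1}\log V_Q\to\Lambda(f)$ uniformly as $p/Q\to\tau$.*

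Up to the remainder, the exchange $(\varphi-\varphi_0,\kappa)\to(\kappa+\pi,\varphi-\varphi_0+\pi)$ acts on (3) by $(V_Q,c_0)\to(1/V_Q,c_0/V_Q)$. This is the spectral duality of Ref. [3]. On its self-dual set $V_Q=1$, we have $\Lambda\to0$ uniformly. Theorems 1 and 2 together show that this description holds **at every transition point of a generic family**.

Theorem 2 is a short consequence of Ref. [5], in the spirit of the generalized Chambers formula of Jitomirskaya and Marx [10]. The new result is Theorem 1.

*Mechanism.*— Once the $k$-th harmonic is marginal, criticality requires the $2k-1$ lower real Fourier coefficients of $\mathrm{tr}\,M$ to remain subexponential. Counting conditions does not settle whether a curve of parameters can achieve this, because the number of solutions grows with $Q$. We show that the relevant part of parameter space has cross section of order at most $Q^{3-2k}$, up to powers of the logarithm of the allowed size. This grows for $k=1$ and decays for $k\geq2$.

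## III. Models and Methods

Constants $C,c$, and those implicit in $\lesssim$, are independent of $Q$ and of the scales $R,r,\delta$ used below. A *conjugacy* is a map $A(x)\mapsto F(x+\tau)^{-1}A(x)F(x)$.

*Known facts.*— We use the following results.

**(F1)** $L(f;y)$ is continuous. In $y$ it is even, convex and piecewise linear, with slopes in $2\pi\mathbb Z$ [5].

**(F2)** Where $L(f;\cdot)$ is positive and affine, the transfer matrices are uniformly hyperbolic. At $y=0$ this places $E$ outside the spectrum. Hyperbolicity is open in $f$ and in the frequency. The invariant lines are holomorphic in $x$ and $f$, and continuous in the frequency [5].

**(F3)** Let $f\not\equiv0$. A real analytic $SL_2$ function that is $\epsilon$-close to $S_f$ on a smaller strip, with $\epsilon$ small, is conjugate there to some $S_{f'}$. Both $f'-f$ and $F-1$ are $O(\epsilon)$. See Ref. [5], restated as Theorem 4.4 of Ref. [11].

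**(F4)** The mean rotation angle $\varrho$ of a real transfer matrix homotopic to a constant is a uniform limit. If $L\leq\delta$ on a compact family, with $\delta>0$, then long products have norm at most $e^{2\delta n}$, uniformly [12]. Both statements pass to nearby frequencies, with small errors, by cutting products into blocks.

**(F5)** Let $N_f$ be the integrated density of states of (1) with potential $-f$. Then $L(f+E)=\int\log|E-E'|\,dN_f(E')$ for complex $E$, and $\varrho(S_{f+E})=\pi(1-N_f(E))$ for real $E$ [12].

*Polynomial transfer matrices.*— Put $z=e^{2\pi ix}$ and $g=2k-1$. Define

$$\mathcal P=\Big\{A(z)=\sum_{|j|\leq k}A_jz^j:\ \det A=1,\ A_{\pm k}\neq0\Big\},\qquad \lambda=\mathrm{tr}A_{-k},\quad\lambda'=\mathrm{tr}A_k .$$

We call $A$ real if it is real on $|z|=1$. Then $\lambda'=\bar\lambda$.

After a generic constant conjugation, the first row of $z^kA$ consists of two forms of degree $2k$ with no common zero on $\mathbb P^1$. The second rows that solve $\det A=1$ then form an affine line. Hence $\det$ is a submersion along $\mathcal P$, and $\mathcal P$ is smooth and irreducible of dimension $4k+3$.

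**Lemma 3.** *Let $f_0$ be critical, with $L(f_0;y)=2\pi ky$ on $[0,2y_0]$. For $f$ near $f_0$, the matrix $S_f$ is conjugate to a real $A_f\in\mathcal P$, by a real $F_f$ with $F_f(x+1)=\pm F_f(x)$. Both are analytic in $f$, and*

$$\log|\lambda(A_f)|=L(f;y_0)-2\pi ky_0 .$$

*The coefficients of $A_{f_0}$ have no common eigenvector. Modulo constant conjugation, $f\mapsto A_f$ is a submersion, even along trigonometric polynomials of some fixed degree.*

The proof is in Appendix A.

Since there is no common eigenvector, the quotient of $\mathcal P$ by constant conjugation is smooth near $A_{f_0}$. It has dimension $4k$, and polynomial invariants give local coordinates [13].

Translating $x$ rotates the phase of $\lambda$. Let $\mathcal Y$ be the local set of real classes with $\lambda>0$, and let $\Phi(f)\in\mathcal Y$ be the corresponding translate of $A_f$. Thus $\Phi$ is a submersion onto a manifold of dimension $2g+1$. We write $\mathcal Y_\lambda$ for the level sets of $\lambda$.

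By convexity, every $f$ near $f_0$ that is critical with acceleration $k$ is mapped into

$$\mathcal Z=\{A\in\mathcal Y_1:\ L(A)=0\}.\tag{4}$$

## IV. Spectral duality

*Proof of Theorem 2.* Choose $y_0$ as in Lemma 3 and set $\Lambda(f)=L(f;y_0)-2\pi y_0$. This is analytic by (F2).

For $f$ near $f_0$, the slope of $L(f;\cdot)$ near $y_0$ is $2\pi$. On $(0,y_0)$ it can therefore only be $0$ or $2\pi$. If the slope at $0^+$ is $2\pi$, then $L(f)=\Lambda\geq0$. If it is $0$ and the energy is in the spectrum, then $L(f)=0$ and $\Lambda<0$. This proves the classification.

For frequencies near $\tau$, the expanding multiplier on an annulus around $\mathrm{Im}\,x=y_0$ is $z^{-1}e^{\phi(x)}$, with $\phi$ holomorphic and uniformly bounded. Multiplying over one unit cell retains only the Fourier modes of $\phi$ that are divisible by $Q$. With $Z=z^Q=e^{i\varphi}$, this gives

$$\mathrm{tr}\,M=\pm e^{Q\hat\phi_0}Z^{-1}\big(1+O(e^{-cQ})\big)\qquad\text{on }\mathrm{Im}\,x=y_0 .$$

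The contracting eigenvalue has been absorbed in the error. Also $\mathrm{Re}\,\hat\phi_0\to\Lambda$ as $p/Q\to\tau$.

Write $\mathrm{tr}\,M=\sum_jc_jZ^j$. Cauchy's estimates give

$$|c_{-1}|=e^{Q\,\mathrm{Re}\hat\phi_0}(1+O(e^{-cQ})),\qquad |c_{-j}|\lesssim|c_{-1}|e^{-c(j-1)Q}\quad(j\geq2).$$

Since $c_j=\bar c_{-j}$, we obtain (3) with $V_Q=|c_{-1}|$. ∎

At a critical point of acceleration $k$, the same computation gives $|c_{k}|=e^{o(Q)}$. The $k$-th harmonic is then marginal.

## V. Integrable structure of the approximants

*Poisson bracket.*— We use the Sklyanin bracket [14] and verify the properties that we need. Let $\langle U,U'\rangle$ be the constant term of $\mathrm{tr}\,UU'$. Put $\mathcal RU=U_{>0}-U_{<0}$, where the subscripts select powers of $z$.

Let $\psi$ be a function of $A$ invariant under constant conjugation. Write $d\psi=\langle\nabla\psi,\delta A\rangle$, $U=(\nabla\psi)A$ and $U'=A\nabla\psi$. Then $U'A=AU$, and invariance gives $U'_0=U_0$. Define

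$$X_\psi=(\mathcal RU')A-A(\mathcal RU)=2(U'_{>0}A-AU_{>0})+[U_0,A].\tag{5}$$

The last expression has no powers below $z^{-k}$. Its analogue with $U_{<0}$ has none above $z^k$. Also $\mathrm{tr}(A^{-1}X_\psi)=0$, so $X_\psi$ is tangent to $\mathcal P$.

The field vanishes if $\nabla\psi$ has only powers $|j|>k$, or if $\nabla\psi=z^jA^{-1}$. It therefore depends only on $d\psi$ restricted to $\mathcal P$. Since $\mathcal R$ is antisymmetric, $\{\chi,\psi\}=d\chi(X_\psi)$ is an antisymmetric bracket on the quotient. It does not involve the frequency.

**Lemma 4.** *Near $A_{f_0}$, the bracket is tangent to the level sets of $(\lambda,\lambda')$ and is nondegenerate on them.*

*Proof.* For $\psi=\lambda$ we have $U=U'=z^kA$, and $X_\psi$ is a constant commutator. The same holds for $\lambda'$.

Conversely, suppose $X_\psi=[\xi,A]$ with $\xi$ constant. Put

$$Y=U_{>0}+\tfrac12(U_0-\xi),\qquad Y'=U'_{>0}+\tfrac12(U_0-\xi).$$

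Then $Y'A=AY$ and $Y'(0)=Y(0)$.

Near $z=0$, write $A=G\,\mathrm{diag}(\mu,\mu^{-1})G^{-1}$, with $G$ holomorphic and $\mu=\lambda z^{-k}(1+O(z))$. With $\eta=\delta G\,G^{-1}$ and $\sigma_3=\mathrm{diag}(1,-1)$,

$$\mathrm{tr}(YA^{-1}\delta A)=\mathrm{tr}\big((Y'-Y)\eta\big)+\mathrm{tr}(YG\sigma_3G^{-1})\,\delta\log\mu .$$

The constant term is a multiple of $\delta\lambda$. The same argument at $\infty$, applied to $U-Y$, gives a multiple of $\delta\lambda'$.

Since $d\psi=\langle U,A^{-1}\delta A\rangle$, the kernel of the bracket is spanned by $d\lambda$ and $d\lambda'$. It is nonzero, and its dimension is even because $4k$ is even. So it has dimension two. ∎

Complex conjugation reverses the sign of $\mathcal R$, so $i\{\cdot,\cdot\}$ is real on $\mathcal Y_\lambda$. It defines a smooth positive Liouville measure there. For $\lambda$ near 1, fix small coordinate balls $\mathcal U_\lambda\subset\mathcal Y_\lambda$, with real polynomial invariants $h_1,\dots,h_{2g}$ as coordinates.

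*Commuting flows.*— Let $Q>k$ be an odd prime, let $0<p<Q$, and put $q=e^{2\pi ip/Q}$. Set

$$M(z)=A(q^{Q-1}z)\cdots A(z),\qquad \mathrm{tr}\,M=P(Z)=\sum_{|j|\leq k}c_jZ^j,\qquad\Delta=P(1).$$

On $\mathcal Y_\lambda$ we have $c_{\pm k}=\lambda^Q$.

By cyclicity of the trace, $\nabla c_j=QZ^{-j}MA^{-1}$. Hence $U=QZ^{-j}M$ and $U'(z)=U(qz)$. With $B=\mathcal RU$, Eq. (5) becomes

$$\dot A=B(qz)A-AB(z),\qquad\dot M=[B,M].\tag{6}$$

In particular the $c_j$ commute.

Choose a basis $p_1=1,p_2,\dots,p_g$ of the real trigonometric polynomials of degree less than $k$, with $p_i(1)=0$ for $i\geq2$. Write

$$P=\lambda^Q(Z^k+Z^{-k}-2)+\sum_{i=1}^g I_i\,p_i(Z),$$

so that $I_1=\Delta$.

*Spectral curve.*— Suppose that $P^2-4$ has simple zeros. Then

$$\mathcal C:\ W+W^{-1}=P(Z)$$

is a smooth curve of genus $g$. Its holomorphic differentials and its real structure are

$$\omega_i=\frac{p_i(Z)\,d\log Z}{W-W^{-1}},\qquad\sigma(Z,W)=(1/\bar Z,\bar W),\qquad\sigma^*\omega_i=-\bar\omega_i .$$

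Let $J$ be its Jacobian, with theta divisor $\Theta$. The real points of $J$ form at most $2^g$ translates of a real $g$-dimensional torus $J^0$. The functions $\theta_i=\mathrm{Im}\int\omega_i$ are flat coordinates on $J^0$.

**Lemma 5.** *Such a fibre $\{I=\text{const}\}\cap\,\mathcal U_\lambda$ embeds in the real points of $J$, with two properties.*

*(a) The Hamiltonian field of $I_i$ is $\pm2Q\,\partial/\partial\theta_i$.*

*(b) Each coordinate $h$ extends to a meromorphic function on $J$. Its polar divisor is at most $C\mathcal D$, where $\mathcal D$ is an effective divisor numerically equivalent to $Q\Theta$.*

*Proof.* Let $\tilde{\mathcal C}$ be the curve $W+W^{-1}=P(z^Q)$. The map $\pi:\tilde{\mathcal C}\to\mathcal C$ is a cyclic cover of degree $Q$. It is totally ramified at the four points over $z=0,\infty$, and unramified elsewhere. Hence $\pi^*$ is injective on $J$ and pulls the principal polarization back to $Q\Theta$ (Ref. [15], Prop. 11.4.3 and Lemma 12.3.1).

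By the spectral correspondence [16], $M$ defines a line bundle $\mathcal M_A$ on $\tilde{\mathcal C}$. Its direct image on the $z$-sphere is $\mathcal O^2$, with $W$ acting as $M$. This bundle determines $M$ up to constant conjugation.

Since $M(qz)A(z)=A(z)M(z)$, the matrix $A$ lifts the deck transformation to $\mathcal M_A$. The lift is an isomorphism for $z\neq0,\infty$. At the four remaining points its leading terms are $(\lambda z^{-k})^{\pm1}$ and $(\lambda z^{k})^{\pm1}$.

Fix $A^0$ in the fibre. On $\mathcal M_A\otimes\mathcal M_{A^0}^{-1}$ these leading terms cancel. The cyclic group thus acts on this bundle, and acts trivially on the fibres at its fixed points. The bundle therefore descends:

$$\mathcal M_A=\mathcal M_{A^0}\otimes\pi^*\mathcal N_A,\qquad\mathcal N_A\in J .$$

If $\mathcal N_A=\mathcal N_{\tilde A}$, we may conjugate so that $M=\tilde M$. Then $A^{-1}\tilde A$ commutes with $M$. It is a holomorphic function on $\tilde{\mathcal C}$ that equals 1 over $z=0$, so $A=\tilde A$. This proves injectivity. Reality of $A$ and $A^0$ makes $\mathcal N_A$ a real point.

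For (a), note that $B+U$ is holomorphic at $0$ and $B-U$ is holomorphic at $\infty$. The Lax flow (6) therefore multiplies $\mathcal N_A$ by the line bundle with transition function $\exp(\pm2tQZ^{-j}W)$ [14]. Pair this velocity with $Z^{j'}d\log Z/(W-W^{-1})$, summing residues at the two points over $Z=0$. The result is $\pm2Q\delta_{jj'}$. Passing to the basis $p_i$ and to the real bracket gives (a).

For (b), let $\mathcal E_{\mathcal N}$ be the direct image of $\mathcal M_{A^0}\otimes\pi^*\mathcal N$. It inherits from $A^0$ a meromorphic lift of $z\mapsto qz$, with poles of order $k$ at $0$ and $\infty$. When $\mathcal E_{\mathcal N}$ is trivial, this lift is a Laurent polynomial matrix. At $\mathcal N_A$ it is $A$.

The bundle is trivial off the pullback $\mathcal D$ of the theta divisor of $\tilde{\mathcal C}$. Locally on $J$, this divisor is cut out by the determinant of a square holomorphic matrix representing the cohomology of $\mathcal E_{\mathcal N}(-1)$. The global frame of $\mathcal E_{\mathcal N}$ with prescribed value at one point is found by inverting this matrix. By Cramer's rule its poles are bounded by $\mathcal D$.

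The determinant of the frame is constant in $z$, so the inverse frame obeys the same bound. An invariant of degree $d$ in $A$ thus has poles bounded by $2d\,\mathcal D$. ∎

*Area estimate.*— We can now bound the set where all harmonics are of moderate size.

**Proposition 6.** *For all $p,Q$ as above and all $R\geq3$,*

$$\int_{\mathcal U_1\cap\{|\Delta|<1,\ \max_j|c_j|<R\}}|\nabla\Delta|\ \lesssim\ Q^{2-g}(\log R)^{g-1}.\tag{7}$$

*Proof. Step 1: singular curves.* For $A=S_f$ with $f=E+z^k+z^{-k}$, the trace of $M$ is a function of both $z^k$ and $z^Q$. Hence $P=c_0(E)+Z^k+Z^{-k}$, and $P^2-4$ has simple zeros for large $E$.

Since $\mathcal P$ is irreducible, singular curves form a null set in $\mathcal U_\lambda$ for almost every $\lambda$. We prove (7) for such $\lambda$ with $\frac12\leq\lambda^Q\leq2$. The case $\lambda=1$ follows by Fatou's lemma at fixed $Q$.

*Step 2: reduction to tori.* By Lemma 4, $|\nabla\Delta|\lesssim\sum_h|\{h,\Delta\}|$. By Lemma 5(a), the Liouville measure is a constant times $Q^{-g}dI\,d\theta$, and $|\{h,\Delta\}|=2Q|\partial h/\partial\theta_1|$. The integral in (7) is therefore at most

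$$CQ^{1-g}\sum_h\int dI\int_{\text{fibre}}|dh\wedge d\theta_2\wedge\dots\wedge d\theta_g| .\tag{8}$$

*Step 3: parametrizing the torus.* In the $Z$-plane, take the unit circle together with the radial segments that join it to the branch points. Let $\Gamma\subset\mathcal C$ be the preimage of this graph. Its complement consists of four discs, so $H_1(\Gamma)\to H_1(\mathcal C)$ is onto.

Consider the Abel map

$$\Gamma^g\to J^0,\qquad(\zeta_1,\dots,\zeta_g)\mapsto\sum_m(\zeta_m+\sigma\zeta_m)+\text{const}.$$

Choose $g$ loops in $\Gamma$ whose symmetrized classes span $H_1(J^0,\mathbb R)$. On their product the map has nonzero degree, so it is onto.

We may therefore bound the inner integral in (8) by pulling it back to $\Gamma^g$, once for each real component of $J$. The pullback of $d\theta_i$ is $2\sum_m\mathrm{Im}\,\omega_i(\zeta_m)$. Expanding the determinant, the integrand is at most

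$$C\sum_m|d_mh|\;\big|\det\big(\mathrm{Im}\,\omega_i(\zeta_n)\big)_{i\geq2,\,n\neq m}\big| ,$$

where $d_m$ is the differential in $\zeta_m$. The minor does not depend on $\zeta_m$.

*Step 4: variation of $h$.* On an edge of $\Gamma$, the pair $(\zeta,\sigma\zeta)$ lies on a complex curve in $\mathcal C\times\mathcal C$. This curve is $Z'=Z$ over the circle and $ZZ'=\text{const}$ over a ray. Both of its projections have degree two.

For maps $\alpha_1,\alpha_2$ from a curve to $J$, the parallelogram law gives

$$\deg(\alpha_1+\alpha_2)^*\Theta\leq2\deg\alpha_1^*\Theta+2\deg\alpha_2^*\Theta .$$

So $\Theta$ has degree at most $8g$ on this curve. By Lemma 5(b), on each component that meets the fibre, $h$ is either constant or takes each value $O(Q)$ times.

On $\mathcal U_\lambda$ the function $h$ is bounded, so $\int|d_mh|\lesssim Q$. Thus (8) is at most

$$CQ^{2-g}\int_{-1}^1dI_1\int dI_2\cdots dI_g\int_{\Gamma^{g-1}}\big|\det\big(\mathrm{Im}\,\omega_i(\zeta_n)\big)_{i\geq2}\big| .\tag{9}$$

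*Step 5: the remaining integral.* Fix $I_1$. Differentiating the equation of $\mathcal C$ gives $d\log Z\wedge d\log W=\sum_{i\geq2}\omega_i\wedge dI_i$. The integrand in (9) is therefore the absolute value of

$$\bigwedge_{n=1}^{g-1}\mathrm{Im}\,(d\log Z_n\wedge d\log W_n)=\bigwedge_{n=1}^{g-1}\big(d\log|Z_n|\wedge d\arg W_n+d\arg Z_n\wedge d\log|W_n|\big).$$

The domain of integration is semialgebraic, with complexity depending only on $k$. On it, $|\log|Z_n||$ and $|\log|W_n||$ are $O(\log R)$. This is because the extreme coefficients of $P$ lie in $[\frac12,2]$ and the others are at most $R$ in modulus.

Each of the $2^{g-1}$ terms is the pullback of the volume form of a product of $g-1$ cylinders of height $O(\log R)$. The maps involved are semialgebraic of bounded complexity, so they have boundedly many isolated preimages. Each term thus integrates to $O((\log R)^{g-1})$, which proves (7). ∎

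## VI. Genericity of acceleration one

We now return to the irrational frequency. For $f$ with $L(f)=0$, define

$$u(r)=L(f+ir),\qquad n(r)=N_f(r)-N_f(-r).$$

By (F5), $u$ is increasing and tends to $0$ with $r$. Since $L(f+E)$ is positive and harmonic for $\mathrm{Im}\,E>0$, the ratio $u(r)/r$ is nonincreasing.

**Lemma 7.** *There is $\varepsilon<1$, depending only on $s$, such that if $L(f)=0$, then $n(r)\geq u(r)^{1+\varepsilon}$ for arbitrarily small $r$.*

The proof is in Appendix B.

**Proposition 8.** *If $k\geq2$, then near $\Phi(f_0)$ the set $\mathcal Z$ of Eq. (4) has zero $(2g-1)$-dimensional Hausdorff measure.*

*Proof. Step 1: a monotone direction.* At the base point, $\Pi=A_{-k}/\lambda$ is a rank-one projection. Write $2\Pi-1=T_1+iT_2$, with $T_1,T_2$ real and traceless. Then $T_1^2-T_2^2=1$ and $\mathrm{tr}\,T_1T_2=0$.

If $T_2$ is not elliptic, the first relation makes $T_1$ hyperbolic. If $T_2$ is elliptic, the second makes $T_1$ hyperbolic or zero. In both cases there is an elliptic $\xi\in sl_2(\mathbb R)$ with $\mathrm{tr}\,\xi T_1=0$.

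The variation $\delta A=\xi A$ then preserves $|\lambda|$ to first order. It turns all directions the same way, at every $x$, and so do nearby variations. Project to $\mathcal Y$, perturbing slightly if the projection vanishes. We obtain a vector $e\neq0$ tangent to $\mathcal Y_1$ such that $\varrho$ is nondecreasing along all directions in an open cone around $e$. We use coordinates in which $\mathcal Y_1$ is a hyperplane.

*Step 2: one ball.* Let $A=\Phi(f)\in\mathcal Z$, and let $\mathcal B$ be the closed ball of radius $C_1r$ around $A$ in $\mathcal Y_1$. Here $C_1$ is a large constant.

Each point of $\mathcal B$ is $\Phi(f+v)$ with $v$ real and $\|v\|_\infty\leq Cr$. The function $\zeta\mapsto L(f+\zeta v+2iCr)$ is positive and harmonic for $|\zeta|<2$. By (F5) and Harnack's inequality,

$$L(f+v)\leq L(f+v+2iCr)\leq3u(2Cr)\lesssim u(r).$$

By (F4), for $p/Q$ close enough to $\tau$,

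$$\max_j|c_j|<e^{CQu(r)}\quad\text{on }\mathcal B.\tag{10}$$

The points $\Phi(f\pm r)$ lie within $O(r)$ of $A$. Their rotation angles differ by $\pi n(r)$, since the conjugacy shifts $\varrho$ by a locally constant amount.

Take any segment in $\mathcal B$ that is parallel to $e$, has length $C_1r$, and has its midpoint within $r$ of $A$. For $C_1$ large, Step 1 compares its endpoints with $\Phi(f\pm r)$. So $\varrho$ increases along it by at least $\pi n(r)$.

By (F4), the rotation angle of the matrix $M(1)$ then increases by at least $\pi Qn(r)-o(Q)$. Each time this angle crosses an interval $[j\pi,(j+1)\pi]$, the trace $\Delta$ sweeps through $[-1,1]$. Integrating over parallel segments gives, for large $Q$,

$$\int_{\mathcal B\cap\{|\Delta|<1\}}|\nabla\Delta|\ \geq\ c\,Q\,n(r)\,r^{2g-1}.\tag{11}$$

*Step 3: covering.* Fix a small $\delta_0>0$. For each point of $\mathcal Z$, choose $r$ as in Lemma 7 with $u(r)\leq\delta_0$. Then $r\lesssim\delta_0$. Vitali's lemma selects disjoint balls $\mathcal B_i$ whose fivefold enlargements cover $\mathcal Z$.

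Take finitely many of them with $u_i(r_i)\in(\delta/2,\delta]$. Choose a large prime $Q$ and the integer $p$ nearest to $Q\tau$, so that (10) and (11) hold for all these balls. Proposition 6 with $\log R=CQ\delta$ gives

$$Q\,\delta^{1+\varepsilon}\sum_ir_i^{2g-1}\ \lesssim\ Q^{2-g}(Q\delta)^{g-1}=Q\,\delta^{g-1}.$$

The factor $Q$ cancels, and the constant does not depend on the finite subfamily. Summing over dyadic $\delta\leq\delta_0$ yields

$$\sum_ir_i^{2g-1}\lesssim\delta_0^{\,g-2-\varepsilon}.$$

Since $g\geq3$ and $\varepsilon<1$, this tends to zero with $\delta_0$. ∎

*Proof of Theorem 1.* The space $\mathfrak B$ is separable. So the critical $f$ with a given acceleration $k\geq2$ are covered by countably many neighborhoods in which Lemma 3 and Proposition 8 apply.

Fix one of them. In it, $\Phi$ is a submersion along trigonometric polynomials of some degree $m$. Condition on the coefficients of $w$ of higher degree. Then

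$$(t,E,a_1,b_1,\dots,a_m,b_m)\mapsto\Phi(E-\mathcal V_t-w)$$

is a $C^1$ submersion from an open subset of $\mathbb R^{2m+2}$ to $\mathcal Y$.

Now $\dim\mathcal Y=2g+1$, and $\mathcal Z$ is null in dimension $2g-1$. The preimage of $\mathcal Z$ is therefore null in dimension $2m$. Its projection to the $2m$ coefficients has Lebesgue measure zero. Fubini's theorem and a countable union prove the first statement, and hence density.

By (F1), $L$ is continuous and the acceleration is upper semicontinuous. So $\{L=0,\ k\geq2\}$ is closed. The spectrum is bounded, which gives openness on a compact interval. ∎

## VII. Discussion

We have shown that, for generic chains of the form (1), the FS at every extended-to-localized transition has the self-dual Aubry-André form. There is no exceptional set of couplings or energies, and no smallness assumption on the potential.

The word "generic" is needed. The family $\mathcal V_t=2t\cos4\pi x$ has a transition at $t=1$ with $k=2$. Almost every perturbation $w$, however small, leaves only critical points with $k=1$. This agrees with the observation in Ref. [4] that a weak first harmonic is relevant at this transition. It contrasts with the localized phase of the same family, where $k=2$ survives perturbation [7,8].

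Several parts of the picture in Ref. [3] lie outside our proof.

- We treat the spectral duality, and do not construct the transformation of eigenstates.
- Our perturbations include sines, so genericity within the class of even potentials is not decided.
- Ladders, chains with several frequencies, and frequencies violating (2) are not covered.

The area estimate itself is uniform in $p/Q$. Condition (2) enters only through the two appendices.

## Appendix A: Proof of Lemma 3

We use Birkhoff's gluing method for $q$-difference equations. For the local theory at $|q|=1$, see Ref. [17].

Near $\mathrm{Im}\,x=y_0$, (F2) gives a holomorphic frame $K$ of determinant one that diagonalizes $S_f$. The expanding multiplier is $z^{-k}e^{\phi}$. By (2), we can solve $\phi-\hat\phi_0=\psi(x+\tau)-\psi(x)$ on a thinner annulus. Absorbing $e^{\pm\psi}$ into $K$ gives

$$K(x+\tau)^{-1}S_f(x)K(x)=\mathrm{diag}(\lambda z^{-k},\lambda^{-1}z^k),\qquad\log|\lambda|=L(f;y_0)-2\pi ky_0.\tag{A1}$$

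We allow $K(x+1)=\pm K(x)$.

Define a rank-two bundle $\mathcal E$ on $\mathbb P^1$ as follows. Its sections are vector functions $v$ on the strip, with the same periodicity as $K$, such that $K^{-1}v$ extends holomorphically to the disc around $z=0$. The complex-conjugate frame imposes the analogous condition at $\infty$. The determinant of $\mathcal E$ is trivial, so $\mathcal E=\mathcal O(a)\oplus\mathcal O(-a)$ with $a\geq0$.

Replacing $K$ by $K\,\mathrm{diag}(z^{\pm1/2},z^{\mp1/2})$ preserves (A1), up to the phase of $\lambda$. It changes $\mathcal E$ by one elementary modification at $0$ and one at $\infty$, which lower and raise the degree. Both are made along the same coordinate axis, selected by the sign.

If $a>0$, choose an axis different from the fibre of the unique subbundle $\mathcal O(a)$. By reality, the same choice works at both points. The two modifications give first $\mathcal O(a-1)\oplus\mathcal O(-a)$ and then $\mathcal O(a-1)\oplus\mathcal O(1-a)$. Repeating this, we make $\mathcal E$ trivial at $f_0$. It then stays trivial nearby, with sections analytic in $f$.

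Let $F$ be a real basis of sections. Its determinant is constant, and we normalize it to one. Since $K^{-1}F$ is holomorphic and invertible on the disc, (A1) shows that $A_f=F(x+\tau)^{-1}S_fF$ has a pole of order $k$ at $0$. The leading coefficient has trace $\lambda$. The same holds at $\infty$, so $A_f\in\mathcal P$.

Suppose the coefficients of $A_{f_0}$ had a common eigenvector. Its eigenvalue would be an invertible Laurent polynomial, hence a monomial. Since $\lambda\neq0$, the monomial has degree $\pm k$. A real eigenvector is then impossible. A nonreal one would make $A_{f_0}$ a rotation of winding number $\pm k$. But $A_{f_0}$, like $S_{f_0}$, is homotopic to a constant.

Finally, let $A\in\mathcal P$ be real and $\epsilon$-close to $A_{f_0}$. On the closed disc, $z^kA_{f_0}$ is conjugate to $\mathrm{diag}(\lambda,z^{2k}/\lambda)$, with $|\lambda|=1$. This splitting is dominated, so it persists for $z^kA$, holomorphically on the disc. Our construction, applied to $F_{f_0}(x+\tau)AF_{f_0}(x)^{-1}$, therefore returns $A$ up to constant conjugation.

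The construction is invariant under conjugacies near the identity. By (F3), $A$ thus comes from a potential $f_0+O(\epsilon)$ on a smaller strip. Hence the derivative of $f\mapsto A_f$ is onto. Trigonometric polynomials are dense and the target is finite-dimensional, so a fixed degree suffices. ∎

## Appendix B: Proof of Lemma 7

*Growth of transfer matrices.*— Let $L(f)=0$. Let $v_n(x)\geq0$ be the logarithm of the norm of the $n$-step transfer matrix, and let $F(n)$ be its mean. We first show that

$$\sup_xv_n\lesssim n^\beta\quad\text{for some }\beta<\tfrac12\text{ depending only on }s.\tag{B1}$$

The argument iterates the subharmonic averaging and the avalanche principle of Refs. [18,19].

The bound is trivial for $\beta=1$. Assume it for some $\beta\in[\frac12,1]$, and put

$$\eta=\tfrac13(\beta-1+1/s)>0,\qquad\beta'=\beta(1-\eta),\qquad y=n^{\beta-1-\eta}.$$

Let $m$ be the largest continued-fraction denominator of $\tau$ not exceeding $n^{1-\eta}$. By (2), $m\geq cn^{(1-\eta)/s}$, so $my\geq cn^\eta$.

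We use three observations.

- For $j<m$ we have $|v_n(x+j\tau)-v_n(x)|\lesssim m^\beta$.
- An interval of length $l$ contains at most $ml+2$ of the points $x+j\tau$ with $0\le j<m$.
- By convexity, the mean of $v_n$ at imaginary part $y'$ is at most $F(n)+Cn|y'|$.

Apply the sub-mean-value inequality on discs of radius $y$ around the points $x+j\tau$, and average over $j$. This gives

$$v_n(x)\leq Cm^\beta+\Big(1+\frac C{my}\Big)\big(F(n)+Cny\big)\leq F(n)+Cn^{\beta'}.\tag{B2}$$

Consequently $\int|v_n-F(n)|\lesssim n^{\beta'}$.

Split a product of length $4n$ into four blocks. By Chebyshev's inequality, there is an $x$ at which the four blocks, the three adjacent pairs and the full product all have log-norms within $O(n^{\beta'})$ of their means.

We use the avalanche principle in the form of Ref. [19]. Suppose that $T_1,\dots,T_4\in SL_2(\mathbb R)$ satisfy $\|T_i\|\geq\mu$ and $\|T_{i+1}T_i\|\geq\epsilon\|T_{i+1}\|\|T_i\|$, with $\mu\epsilon$ larger than an absolute constant. Then

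$$\log\|T_4T_3T_2T_1\|=\sum_{i=1}^3\log\|T_{i+1}T_i\|-\log\|T_2\|-\log\|T_3\|+O(1).$$

Put $G(n)=F(2n)-F(n)$. If $G(n)\geq C_1n^{\beta'}$ with $C_1$ large, the hypotheses hold and give

$$G(2n)\geq2G(n)-C_2n^{\beta'} .$$

Choose $C_1>C_2/(2-2^{\beta'})$. The assumption then persists under doubling, and $G(2^jn)\geq c2^j$ for all $j$. This contradicts $L(f)=0$.

Hence $G(n)\lesssim n^{\beta'}$ for all $n$, and $F(2^j)\lesssim2^{j\beta'}$. By (B2) and subadditivity, $\sup v_n\lesssim n^{\beta'}$ for every $n$. As long as $\beta\geq\frac12$, the number $\eta$ is bounded below, because $s<2$. Finitely many steps therefore prove (B1).

*Choice of scales.*— For $r\leq e^{-Cn^\beta}/n$, expanding the perturbed product and using (B1) gives $u(r)\lesssim n^{\beta-1}$. Therefore

$$u(r)\lesssim(\log1/r)^{-(1-\beta)/\beta}.\tag{B3}$$

Choose $\varepsilon$ with $\beta/(1-\beta)<\varepsilon<1$. Suppose that $n(t)<u(t)^{1+\varepsilon}$ for all small $t$. By (F5),

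$$r\,u'(r)=\int_0^\infty n(t)\,\frac{2r^2t}{(r^2+t^2)^2}\,dt .$$

We have $u(t)\leq u(r)\max(1,t/r)$ and $1+\varepsilon<2$. So small $t$ contribute $O(u(r)^{1+\varepsilon})$. The remaining $t$ contribute $O(r^2)=O(u(r)^2)$.

Thus $ru'\lesssim u^{1+\varepsilon}$, which integrates to $u(r)\geq c(\log1/r)^{-1/\varepsilon}$. This contradicts (B3). ∎
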